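\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs,enumerate,a4wide}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbf R}
\newcommand{\bP}{\mathbf P}
\newcommand{\tP}{\widetilde{\mathbf P}}
\newcommand{\tE}{\widetilde{\mathbf E}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathscr P}
\newcommand{\sL}{\mathsf L}
\newcommand{\col}{\mathsf c}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ei}{\mathbf e_i}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\rate}{rate}
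\DeclareMathOperator{\Lip}{Lip}

\begin{document}

\title[Large deviations for the interchange process]
{The full large deviation principle for the interchange process}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a full large deviation principle for the trajectories of the interchange process on a $d$-dimensional box of side $N$, on all time scales between $N$ and $N^2$. For $d=1$ the rate function is Brenier's action, as predicted by Kotowski and Vir\'ag. For $d\geq2$ it is the restriction of this action to flows without mean current. We also find the asymptotic number and the typical shape of the words of length $M$ in adjacent transpositions with an exactly prescribed product, for $N^2\ll M\ll N^3/\log N$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The interchange process is one of the basic models of a random permutation evolving in time: a labelled particle sits on each vertex of a graph, and neighbouring particles are exchanged at random. As all sites remain occupied, it is also a microscopic model of an incompressible fluid. The natural limits of its trajectories are Brenier's generalised incompressible flows \cite{Br89}, i.e., probability measures on paths with uniform time marginals. In dimension one they are also called permuton processes \cite{RVV19}.

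Kotowski and Vir\'ag \cite{KV22} discovered that on an interval with $N$ sites, on the time scale $N^\alpha$ with $1<\alpha<2$, the large deviations of the process are governed by Brenier's action. They proved the upper bound in general, and the lower bound at generalised solutions of the Euler equations which satisfy certain regularity assumptions. As an application they counted the long words in adjacent transpositions whose product is \emph{close} to the reverse permutation.

Two problems are left open in the introduction of \cite{KV22}. The first is to prove the lower bound for arbitrary permuton processes. The second is to treat words whose product is \emph{exactly} the reverse permutation. Earlier, Rahman, Vir\'ag and Vizer \cite{RVV19} had asked whether such long words can be counted for an arbitrary target permuton. We solve these problems here, the first one in every dimension.

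Let $Q=[0,1]^d$ and $\Lambda_N=\{\frac1{2N},\frac3{2N},\dots,\frac{2N-1}{2N}\}^d$. The particles on each nearest neighbour edge of $\Lambda_N$ are exchanged at rate $T/2$, where $T=T_N$ satisfies
\begin{equation}\label{eq:scale}
N\ll T\ll N^2 .
\end{equation}
Here $a\ll b$ means that $a/b\to0$ as $N\to\infty$. Let $(X^z_t)_{t\in[0,1]}$ be the path of the particle starting at $z$, let $D$ be the Skorokhod space of paths $[0,1]\to Q$, and set
\[
n:=N^d,\qquad a_N:=\frac{N^{d+2}}{T},\qquad
\Pi_N:=\frac1n\sum_{z\in\Lambda_N}\delta_{X^z}\in\cP(D).
\]
The space $\cP(D)$ carries the weak topology. The \emph{action} of $\Pi\in\cP(D)$ is
\[
\cA(\Pi):=\frac12\int\!\!\int_0^1|\dot\gamma_t|^2\dd t\dd\Pi(\gamma),
\]
with $\cA(\Pi)=\infty$ unless $\Pi$-almost every path is absolutely continuous. We call $\Pi$ \emph{admissible} if $\cA(\Pi)<\infty$, if $\gamma_t$ is uniformly distributed on $Q$ for every $t$, and if the mean current vanishes:
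\begin{equation}\label{eq:current}
J(\Pi,u):=\int\!\!\int_0^1u(t,\gamma_t)\cdot\dot\gamma_t\dd t\dd\Pi(\gamma)=0
\qquad\text{for all }u\in C([0,1]\times Q;\R^d).
\end{equation}
Put $I(\Pi)=\cA(\Pi)$ if $\Pi$ is admissible, and $I(\Pi)=\infty$ otherwise.

\begin{theorem}\label{thm:main}
Let $d\geq1$ and assume \eqref{eq:scale}. Then $I$ has compact sublevel sets, and for all open sets $O$ and closed sets $F$ in $\cP(D)$,
\[
\liminf_{N\to\infty}\frac1{a_N}\log\bP(\Pi_N\in O)\geq-\inf_OI,\qquad
\limsup_{N\to\infty}\frac1{a_N}\log\bP(\Pi_N\in F)\leq-\inf_FI .
\]
\end{theorem}

For $d=1$, condition \eqref{eq:current} follows from the other two, so that $I$ is the rate function of \cite{KV22}. For $d\geq2$ it is a real restriction. For instance, it excludes the flow of any non-zero smooth divergence-free vector field $u$, since then $J(\Pi,u)=2\cA(\Pi)>0$.

The second result concerns $d=1$. A \emph{permuton} is a probability measure on $[0,1]^2$ with uniform marginals. We identify $\{1,\dots,N\}$ with $\Lambda_N$, and say that permutations $\sigma_N\in S_N$ converge to $\mu$ if the measures $\mu_{\sigma_N}:=\frac1N\sum_z\delta_{(z,\sigma_N(z))}$ converge weakly to $\mu$. Brenier's least action is
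\begin{equation}\label{eq:least}
\cE(\mu):=\inf\big\{I(\Pi):(\gamma_0,\gamma_1)\text{ has law $\mu$ under }\Pi\big\}.
\end{equation}
A \emph{word of length $M$ for $\sigma$} is a sequence of adjacent transpositions with $s_M\circ\dots\circ s_1=\sigma$. By performing $s_j$ at time $j/(M+1)$ we associate with it an empirical measure of trajectories in $\cP(D)$.

\begin{theorem}\label{thm:words}
Let $\sigma_N\in S_N$ converge to a permuton $\mu$. Let $M=M_N$ have the parity of $\sigma_N$ and satisfy $N^2\ll M\ll N^3/\log N$. Then $\cE(\mu)<\infty$, and the following assertions hold.
\begin{enumerate}[(i)]
\item The number of words of length $M$ for $\sigma_N$ equals
\[
(N-1)^M\exp\Big(-\big(\cE(\mu)+o(1)\big)\frac{N^4}{2M}\Big).
\]
\item With probability tending to one, the empirical measure of a uniformly chosen such word lies in any given neighbourhood of the set of minimisers in \eqref{eq:least}.
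\end{enumerate}
\end{theorem}

For the reverse permuton it is known \cite{Br89}, \cite[Theorem 2]{RVV19} that the unique minimiser is the sine curve process $\frac12(1+\xi_1\cos\pi t+\xi_2\sin\pi t)$, where $\xi$ is uniform on the unit sphere of $\R^3$. Its action is $\pi^2/24$.\footnote{The constant $\pi^2/6$ in the enumeration formula of \cite{KV22} is the action of this process on $[-1,1]$. On $[0,1]$, which is the normalisation matching the speed $N^3/T$, it has to be divided by $4$.} We thus obtain:

\begin{corollary}
If $N^2\ll M\ll N^3/\log N$ and $M\equiv\binom N2$ modulo $2$, then the reverse permutation has $(N-1)^M\exp(-(\frac{\pi^2}{48}+o(1))N^4/M)$ words of length $M$. A uniformly chosen one converges in probability to the sine curve process.
\end{corollary}

The main idea comes from the proof by Gigli and Maas \cite{GM13} that discrete transportation metrics converge to the Wasserstein metric. They replace a solution of the continuity equation by a regular and strictly positive one, by convolution and by mixing with the uniform density. By convexity this does not increase the action, and only regular solutions have to be compared with their lattice counterparts. We apply this to each phase of a flow that has been split according to the itineraries of its particles. Neither the Euler equations nor the regularity of the pressure, which is the obstacle in \cite{KV22}, play a role. Section \ref{sec:plan} describes the plan, Section \ref{sec:est} contains the estimates, and Section \ref{sec:end} puts them together.

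\medskip
Let us indicate where the other tools come from. Multiphase flows go back to Brenier \cite{Br99}, and phase-wise smoothing was used by Baradat and Monsaingeon \cite{BM20} for the small noise limit of an entropic variational problem. Biasing an exchange by the difference of two velocities is taken from \cite{KV22}, where the upper bound in Theorem \ref{thm:main} is proved for $d=1$ and $T=N^\alpha$. Colours were used to study large deviations of trajectories by Quastel, Rezakhanlou and Varadhan \cite{QRV99}, for exclusion on the diffusive scale. We also use the superexponential one-block estimate \cite{KOV89}, Yau's relative entropy method \cite{Ya91}, G\"artner's transform \cite{Ga88} (see \cite{LL19} for its use in biased card shuffling) and Davies' exponential weights \cite{Da87}. The versions we need are proved below. Words of minimal length, which for the reverse permutation were counted by Stanley \cite{St84} and described by Dauvergne \cite{Dau22}, lie outside our range of $M$.

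\section{Preliminaries}

Constants $C$ may change from line to line. They never depend on $N$ or on the block length $\ell$ introduced below. By \eqref{eq:scale} we have $n\ll a_N$, so factors $C^n$ are negligible on the exponential scale $a_N$.

\subsection{Generalised flows}
We metrise $\cP(D)$ by the $1$-Wasserstein distance $W$ associated with the usual Skorokhod distance, which is dominated by the uniform distance. For $m\geq1$ put $t_j=j/m$. Let $\sL_m\Pi$ be the image of $\Pi$ under piecewise affine interpolation at the times $t_j$, and set
\begin{gather*}
\osc_m(\gamma):=\max_{j<m}\sup_{t\in[t_j,t_{j+1}]}|\gamma_t-\gamma_{t_j}|_\infty\leq1,
\qquad \omega_m(\Pi):=\int\osc_m\dd\Pi,\\
J_m(\Pi,u):=\int\sum_{j<m}u(t_j,\gamma_{t_j})\cdot(\gamma_{t_{j+1}}-\gamma_{t_j})\dd\Pi(\gamma).
\end{gather*}
Then $W(\Pi,\sL_m\Pi)\leq2\sqrt d\,\omega_m(\Pi)$ and $J_m(\sL_m\Pi,u)=J_m(\Pi,u)$.

\begin{lemma}\label{lem:flows}
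The following assertions hold.
\begin{enumerate}[(i)]
\item If $u$ is Lipschitz and $\cA(\Pi)<\infty$, then
$|J(\Pi,u)-J_m(\Pi,u)|\leq 3\Lip(u)(1+\cA(\Pi))/m$.
\item The sets $\{\cA\leq L\}$ are compact, and $J(\cdot,u)$ is continuous on them for every continuous $u$. The sets $\{I\leq L\}$ are compact.
\item If $d=1$, then every $\Pi$ with finite action and uniform time marginals is admissible.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $l_j$ be the length of $\gamma$ on $[t_j,t_{j+1}]$. The contribution of $\gamma$ to the difference in (i) is at most $\Lip(u)\sum_j(\frac1m+l_j)l_j$. Since $\sum_jl_j^2\leq\frac1m\int_0^1|\dot\gamma_t|^2\dd t$, we get (i).

The functional $\gamma\mapsto\int_0^1|\dot\gamma_t|^2\dd t$ has compact sublevel sets in $C([0,1];Q)$. By Prokhorov's theorem $\{\cA\leq L\}$ is compact in $\cP(C([0,1];Q))$, and hence in $\cP(D)$ with the same topology. On this set the time marginals and $J_m(\cdot,u)$ are continuous. Now (ii) follows by uniform approximation, using (i) and the bound $|J(\Pi,u)|\leq\|u\|_\infty\sqrt{2\cA(\Pi)}$.

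By the same bound it suffices to prove (iii) for $u=\partial_xU$ with $U$ smooth. In this case $J(\Pi,u)=\int_0^1\big(U(1,x)-U(0,x)-\int_0^1\partial_tU(t,x)\dd t\big)\dd x=0$.
\end{proof}

\subsection{Changes of measure}
We recall some standard facts, see \cite[Appendix 1]{KL99}. The relative entropy satisfies, for bounded functions $f$ and events $\Omega$,
\begin{equation}\label{eq:ent}
\mu[f]\leq H(\mu|\nu)+\log\nu[e^f],\qquad
\mu(\Omega)\log\frac1{\nu(\Omega)}\leq H(\mu|\nu)+\log2 .
\end{equation}
Let $\bP$ and $\tP$ be the laws on $[0,t]$ of two processes with the same initial law, in which the edge $e$ is exchanged at a constant rate $r$, respectively at a rate $\tilde r_e>0$ depending on time and on the configuration. Then
\begin{equation}\label{eq:girsanov}
H(\tP|\bP)=\tE\int_0^t\sum_e\Big(\tilde r_e\log\frac{\tilde r_e}r-\tilde r_e+r\Big)\dd s .
\end{equation}
The square of $\mathrm d\tP/\mathrm d\bP$ equals $\exp\int_0^t\sum_e(\tilde r_e-r)^2/r\dd s$ times the density of the process with rates $\tilde r_e^2/r$. Hence, by the Cauchy--Schwarz inequality,
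\begin{equation}\label{eq:L2}
\bP(\Omega)\geq e^{-bt}\,\tP(\Omega)^2\qquad\text{if }\ \sum_e(\tilde r_e-r)^2/r\leq b\ \text{ at all times.}
\end{equation}

\subsection{Some properties of the interchange process}
In sums over edges we always write $e=(x,y)$ with $y=x+\ei/N$, so that $i$ is the direction of $e$. The midpoint of $e$ is $\bar e$.

Given predictable $\R^d$-valued processes $w=(w^z_t)_{z\in\Lambda_N}$, put $\nabla_ew_t:=(w_t^z-w_t^{z'})\cdot\ei$, where $z$ and $z'$ are the particles at $x$ and $y$ just before time $t$. Define
\[
Y(w):=\frac1n\sum_z\int_0^1w^z_t\cdot\mathrm dX^z_t-\frac1{4n}\int_0^1\sum_e(\nabla_ew_t)^2\dd t .
\]

\begin{lemma}\label{lem:mart}
For every $A>0$ we have $\bP(Y(w)\geq L)\leq e^{-a_N(L-o(1))}$, uniformly in $L$ and in all $w$ with $|w^z_t|\leq A$.
\end{lemma}

\begin{proof}
An exchange on $e$ increases $\frac{a_N}n\sum_z\int w^z\cdot\mathrm dX^z$ by $\frac NT\nabla_ew$. Therefore
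\[
\exp\Big(\frac{a_N}n\sum_z\int_0^1w_t^z\cdot\mathrm dX_t^z-\frac T2\int_0^1\sum_e\big(e^{\frac NT\nabla_ew_t}-1\big)\dd t\Big)
\]
is the final value of a martingale with mean one. Moreover,
\[
\frac T2\sum_e\big(e^{\frac NT\nabla_ew}-1\big)
=\frac N2\sum_e\nabla_ew+\frac{a_N}{4n}\sum_e(\nabla_ew)^2+O\Big(a_N\frac NT\Big).
\]
The first sum on the right telescopes along each lattice line, so that term is $O(n)$. Thus the exponent equals $a_N(Y(w)+o(1))$, and Markov's inequality applies.
\end{proof}

Suppose now that each particle carries a colour from a finite set $\cC$. Let $\eta_t(x)$ be the colour at site $x$ at time $t$, and let $\eta^e$ be the configuration $\eta$ after an exchange on $e$.

Fix $\ell\geq2$. Cut every lattice line, in each of the $d$ directions, into consecutive \emph{blocks} of $\ell$ sites, discarding fewer than $\ell$ sites at its end. There are at most $n/\ell$ blocks in each direction, and different blocks share no edge. For a block $B$ let $x_B$ be its first site and $\eta_B(a)$ the proportion of its sites with colour $a$. Set
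\[
R_B(\eta):=\sum_{a,b\in\cC}\Big|\frac1\ell\#\{e\subset B:\eta(x)=a,\ \eta(y)=b\}-\eta_B(a)\eta_B(b)\Big|\leq2,
\qquad R_\ell:=\frac\ell n\sum_BR_B .
\]
At most $dn(\frac1\ell+\frac\ell N)$ edges lie in no block. Hence, for functions $g_i(x,a,b)$ which are bounded and Lipschitz in $x$,
\begin{equation}\label{eq:replace}
\Big|\frac1n\sum_eg_i(\bar e,\eta(x),\eta(y))-\frac\ell n\sum_B\sum_{a,b}g_i(x_B,a,b)\eta_B(a)\eta_B(b)\Big|
\leq C\Big(R_\ell(\eta)+\frac1\ell+\frac\ell N\Big).
\end{equation}
In the second sum $i$ is the direction of $B$. The constant depends only on $d$ and on the two bounds for the $g_i$.

\begin{lemma}[One-block estimate]\label{lem:block}
There is a constant $C=C(d,|\cC|)$ such that for every $\ell\geq2$,
\[
\lim_{N\to\infty}\frac1{a_N}\log\max_{\eta_0}\bP\Big(\int_0^1R_\ell(\eta_t)\dd t>\frac C{\sqrt\ell}\Big)=-\infty .
\]
\end{lemma}

\begin{proof}
Rearrange the colours in a block $B$ uniformly at random. Sampling four sites of $B$ with and without replacement gives laws at total variation distance $O(1/\ell)$. So each frequency in $R_B$ has mean $\eta_B(a)\eta_B(b)+O(1/\ell)$ and variance $O(1/\ell)$. The mean of $R_B$ is thus at most $r_\ell:=C_0|\cC|^2/\sqrt\ell$, with $C_0$ universal.

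Let $\pi$ be the uniform measure on $\cC^{\Lambda_N}$, which is reversible. For $f$ with $\pi[f^2]=1$, put $D_e(f)=\pi[(f(\eta^e)-f(\eta))^2]$ and let $f_B$ be the average of $f$ over all permutations of $B$. Adjacent transpositions generate $S_\ell$, so $\pi[(f-f_B)^2]\leq K_\ell\sum_{e\subset B}D_e(f)$ with $K_\ell$ depending only on $\ell$. Consequently
\[
\pi[R_Bf^2]\leq2\pi[R_Bf_B^2]+4\pi[(f-f_B)^2]\leq2r_\ell+4K_\ell\sum_{e\subset B}D_e(f).
\]
Fix $A>0$. For large $N$ we have $4A\ell K_\ell N^2/T\leq T/4$, and then
\[
Aa_N\,\pi[R_\ell f^2]-\frac T4\sum_eD_e(f)\leq2dr_\ell Aa_N .
\]
Since $\frac T4\sum_eD_e$ is the Dirichlet form of the process, the Feynman--Kac formula shows that $\exp(Aa_N\int_0^1R_\ell(\eta_t)\dd t)$ has mean at most $e^{2dr_\ell Aa_N}$ when $\eta_0$ has law $\pi$. For fixed $\eta_0$ we infer that $\bP(\int_0^1R_\ell(\eta_t)\dd t>3dr_\ell)\leq|\cC|^ne^{-dr_\ell Aa_N}$. As $A$ is arbitrary, the claim follows.
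\end{proof}

\subsection{The biased shuffle on the interval}\label{sec:shuffle}
Here $d=1$ and the sites are $1,\dots,N$. A permutation $\sigma$ records the position $\sigma(z)$ of each particle $z$. Let $p_t(\sigma,\tau)=p_t(\tau\sigma^{-1})$ be the transition probability when every edge has rate $\frac12$. It is symmetric, and $p_{s+t}(\tau\sigma)\geq p_t(\tau)p_s(\sigma)$. The permutation $X_1$ has law $p_T$.

Give the particles integer colours. For $\beta\in(0,\frac12]$ put $r_\pm=\frac12(1\pm\beta)$ and $\lambda=r_+/r_-$, so that
\[
1+2\beta\leq e^{2\beta}\leq\lambda\leq e^{3\beta}.
\]
In the \emph{$\beta$-biased shuffle} each edge has three independent clocks. The first, of rate $r_+$, puts its two particles in increasing order of colour. The second, of rate $r_-$, puts them in decreasing order. Both do nothing if the colours agree. The third, of rate $\frac12$, exchanges the particles if their colours agree. Let $\tilde p_t$ be the transition probability. If at most $b$ edges can carry two different colours at the same time, then \eqref{eq:L2} gives
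\begin{equation}\label{eq:unbias}
p_t(\sigma,\tau)\geq e^{-b\beta^2t/2}\,\tilde p_t(\sigma,\tau)^2 .
\end{equation}
Fix a threshold and call a particle \emph{low} if its colour does not exceed it, and \emph{high} otherwise. Let $k$ be the number of low particles. For $0\leq x\leq N$, the \emph{height} $h_t(x)$ is the number of low particles in $\{x+1,\dots,N\}$. Always $h_t(x)\geq(k-x)_+$, with equality for $x\in\{0,N\}$.

\begin{lemma}\label{lem:shuffle}
The following assertions hold.
\begin{enumerate}[(i)]
\item If two shuffles use the same clocks and $h_0\geq h_0'$, then $h_t\geq h'_t$ for all $t$.
\item The function $u_t(x)=\tE\lambda^{h_t(x)}$ solves
\begin{equation}\label{eq:gartner}
\partial_tu(x)=r_-u(x-1)+r_+u(x+1)-u(x),\qquad0<x<N .
\end{equation}
The functions $1$ and $\lambda^{-x}$ are solutions too, and $\lambda^{-x/2}e^{-\beta^2t/2}$ is a supersolution.
\end{enumerate}
\end{lemma}

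\begin{proof}
The first two clocks of the edge $(x,x+1)$ replace $h(x)$ by $\max\{h(x+1),h(x-1)-1\}$ and $\min\{h(x-1),h(x+1)+1\}$ respectively. Both maps are monotone, which gives (i).

Let $\zeta_x=h(x-1)-h(x)\in\{0,1\}$ and $U=\lambda^h$. The generator maps $U(x)$ to $\beta(\zeta_x-\zeta_{x+1})U(x)$. On the other hand $r_-(U(x-1)-U(x))=\beta\zeta_xU(x)$ and $r_+(U(x+1)-U(x))=-\beta\zeta_{x+1}U(x)$. This proves \eqref{eq:gartner}. The rest follows by substitution, using $2\sqrt{r_+r_-}-1\leq-\beta^2/2$.
\end{proof}

\section{Proof of the main results}

\subsection{Ingredients and plan of the proof}\label{sec:plan}

We first single out the flows that will be transferred to the lattice.

\begin{definition}[Regular flows]
A regular flow with finite colour set $\cC$ is a family of smooth maps $\rho^c:[0,1]\times Q\to(0,\infty)$ and $V^c:[0,1]\times Q\to\R^d$, $c\in\cC$, such that
\[
\partial_t\rho^c+\nabla\cdot V^c=0,\qquad\sum_c\rho^c=1,\qquad\sum_cV^c=0,\qquad
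V^c_i=0\ \text{ if }x_i\in\{0,1\}.
\]
We write $v^c:=V^c/\rho^c$, $\psi^c:=\log\rho^c$ and
$\cA(\rho,V):=\frac12\sum_c\int_0^1\int_Q|V^c|^2/\rho^c\dd x\dd t$.
\end{definition}

\begin{definition}[From regular flows to $\Lambda_N$]\label{def:tilt}
Given a regular flow, let $\nu_t(\eta):=\prod_x\rho^{\eta(x)}(t,x)$. Under $\tP$ the initial colours $\eta_0$ have law $\nu_0$, and the edge $e$ is exchanged at rate
\[
\tilde r_e(t,\eta):=\frac T2+\frac N2\big(v_i^{\eta(x)}-v_i^{\eta(y)}\big)(t,\bar e).
\]
Under $\bP$ the initial colours have law $\nu_0$ and all rates equal $T/2$.
\end{definition}

The rates are positive for large $N$. The failure of $\nu_t$ to solve the forward equation of $\tP$ is measured by
\[
F_t(\eta):=\sum_e\Big(\tilde r_e(t,\eta^e)\frac{\nu_t(\eta^e)}{\nu_t(\eta)}-\tilde r_e(t,\eta)\Big)-\partial_t\log\nu_t(\eta).
\]
The continuity equation removes from $F_t$ all terms that depend on a single site.

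\begin{lemma}\label{lem:defect}
Uniformly in $t$ and $\eta$,
\[
F_t(\eta)=\frac12\sum_e\big(v_i^{\eta(x)}\partial_i\psi^{\eta(y)}+v_i^{\eta(y)}\partial_i\psi^{\eta(x)}\big)(t,\bar e)+o(n).
\]
\end{lemma}

\begin{proof}
Write $a=\eta(x)$, $b=\eta(y)$, and evaluate functions at $(t,\bar e)$. We have $\nu_t(\eta^e)/\nu_t(\eta)=1+\frac1N(\partial_i\psi^a-\partial_i\psi^b)+O(N^{-2})$. So the term of $e$ in $F_t$ equals
\[
\frac T{2N}(\partial_i\psi^a-\partial_i\psi^b)-N(v_i^a-v_i^b)
-\frac12(v_i^a-v_i^b)(\partial_i\psi^a-\partial_i\psi^b)+O\Big(\frac T{N^2}\Big).
\]
We sum over $e$ and group by sites. Along a lattice line the differences $\partial_i\psi^a-\partial_i\psi^b$ add up to $O(1)$. Hence the first and the last term contribute $O(nT/N^2)=o(n)$. By the boundary condition, the second term contributes
\[
-N\sum_{x,i}\Big(v_i^{\eta(x)}\big(t,x+\tfrac{\ei}{2N}\big)-v_i^{\eta(x)}\big(t,x-\tfrac{\ei}{2N}\big)\Big)
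=-\sum_x\nabla\cdot v^{\eta(x)}(t,x)+o(n).
\]
The third term contributes the sum in the statement, plus $-\sum_x(v^{\eta(x)}\cdot\nabla\psi^{\eta(x)})(t,x)+o(n)$. Since $\partial_t\psi^c+\nabla\cdot v^c+v^c\cdot\nabla\psi^c=0$, the two sums over sites cancel with $-\partial_t\log\nu_t(\eta)$.
\end{proof}

The plan is as follows. Given an admissible $\Pi$, we colour each path by its approximate positions at the times $t_0,\dots,t_m$. Following $\Pi$ then amounts to bringing each colour to a prescribed place at each of these times, which is a condition on the colour densities alone. Proposition \ref{prop:reg} replaces these densities by a regular flow without increasing the action. Proposition \ref{prop:follow} shows that $\tP$ follows this flow at entropy cost $a_N(\cA(\rho,V)+o(1))$. Proposition \ref{prop:upper} controls the motion between the times $t_j$, and also contains the estimates for the upper bound.

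Theorem \ref{thm:main} only leads to some permutation near a given target. To hit the target exactly, we show in Proposition \ref{prop:cheap} that \emph{every} permutation with small mean displacement can be produced at negligible cost.

\subsection{Estimates}\label{sec:est}

We begin with the regularisation, which is modelled on that of \cite{GM13}.

\begin{proposition}\label{prop:reg}
Let $\Pi$ be admissible and let $\col:D\to\cC$ be a Borel map into a finite set. There are regular flows $(\rho_s,V_s)$, $0<s<1$, with $\cA(\rho_s,V_s)\leq\cA(\Pi)$, such that for all $t\in[0,1]$ and $\varphi\in C(Q\times\cC)$,
\begin{equation}\label{eq:regconv}
\lim_{s\to0}\sum_c\int_Q\varphi(x,c)\rho_s^c(t,x)\dd x=\int\varphi(\gamma_t,\col(\gamma))\dd\Pi(\gamma).
\end{equation}
\end{proposition}

\begin{proof}
Let $\chi$ on $\R$ and $\kappa$ on $\R^d$ be smooth radial probability densities supported in the ball of radius $s$. Let $G$ be the group generated by the reflections in the faces of $Q$, and let $g'$ be the linear part of $g\in G$. The cubes $gQ$ tile $\R^d$. Put
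\[
K(x,y):=\sum_{g\in G}\kappa(x-gy),\qquad\mathbf K(x,y):=\sum_{g\in G}\kappa(x-gy)\,g' .
\]
The kernel $K$ is symmetric, and $\int_QK(x,y)\dd y=1$. For $x,y\in Q$ we have $|x-y|\leq|x-gy|$, so $K(x,y)=0$ if $|x-y|>s$. For $\xi\in\R^d$ and $g\in G$,
\begin{equation}\label{eq:kernel}
\nabla_yK\cdot\xi=-\nabla_x\cdot(\mathbf K\xi),\qquad
\mathbf K(gx,y)=g'\mathbf K(x,y),\qquad|\mathbf K\xi|\leq K|\xi| .
\end{equation}
Extend each path by constants outside $[0,1]$, and define the smooth functions
\begin{align*}
\bar\rho^c(t,x)&:=\int_{\{\col=c\}}\int_\R\chi(t-r)K(x,\gamma_r)\dd r\dd\Pi(\gamma),\\
\bar V^c(t,x)&:=\int_{\{\col=c\}}\int_\R\chi(t-r)\mathbf K(x,\gamma_r)\dot\gamma_r\dd r\dd\Pi(\gamma).
\end{align*}
The first relation in \eqref{eq:kernel} and an integration by parts in $r$ give the continuity equation. The second, applied to the reflection in a face, gives the boundary condition. Since the marginals of $\Pi$ are uniform we have $\sum_c\bar\rho^c=1$, and \eqref{eq:current} gives $\sum_c\bar V^c=0$. Hence
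\[
\rho_s^c:=(1-s)\bar\rho^c+\frac s{|\cC|},\qquad V_s^c:=(1-s)\bar V^c
\]
is a regular flow. The third relation in \eqref{eq:kernel} and the Cauchy--Schwarz inequality yield
\[
\frac{|V^c_s|^2}{\rho^c_s}(t,x)\leq\int_{\{\col=c\}}\int_\R\chi(t-r)K(x,\gamma_r)|\dot\gamma_r|^2\dd r\dd\Pi(\gamma).
\]
Summing over $c$ and integrating, we get $\cA(\rho_s,V_s)\leq\cA(\Pi)$. Finally, \eqref{eq:regconv} follows from the continuity of the paths and dominated convergence.
\end{proof}

Next we show that the process of Definition \ref{def:tilt} follows its flow at the right cost.

\begin{proposition}\label{prop:follow}
For every regular flow we have $H(\tP|\bP)/a_N\to\cA(\rho,V)$. Moreover, for all $t\in[0,1]$ and $\varphi\in C(Q\times\cC)$,
\begin{equation}\label{eq:lln}
\frac1n\sum_x\varphi(x,\eta_t(x))\to\sum_c\int_Q\varphi(x,c)\rho^c(t,x)\dd x
\qquad\text{in $\tP$-probability.}
\end{equation}
\end{proposition}

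\begin{proof}
In this proof $o(1)$ refers to $N\to\infty$ with $\ell$ fixed.

\smallskip\noindent{\bf Step 1: The one-block estimate under $\tP$.}
A Taylor expansion in \eqref{eq:girsanov} gives
\begin{equation}\label{eq:cost}
\frac{H(\tP|\bP)}{a_N}=\tE\int_0^1\frac1{4n}\sum_e\big(v_i^{\eta_t(x)}-v_i^{\eta_t(y)}\big)^2(t,\bar e)\dd t+O\Big(\frac NT\Big).
\end{equation}
In particular $H(\tP|\bP)\leq Ca_N$. By \eqref{eq:ent}, the event in Lemma \ref{lem:block} has vanishing $\tP$-probability. Since $R_\ell\leq2d$, we obtain
\begin{equation}\label{eq:Rsmall}
\tE\int_0^1R_\ell(\eta_t)\dd t\leq\frac C{\sqrt\ell}+o(1).
\end{equation}

\noindent{\bf Step 2: The entropy at fixed times.}
Let $\mu_t=f_t\nu_t$ be the law of $\eta_t$ under $\tP$, and put $H_t=H(\mu_t|\nu_t)$. Then $H_0=0$. Using $\log s\leq s-1$ and the substitution $\eta\mapsto\eta^e$, we find
\[
\frac{\mathrm dH_t}{\mathrm dt}
=\sum_\eta\mu_t(\eta)\Big(\sum_e\tilde r_e(t,\eta)\log\frac{f_t(\eta^e)}{f_t(\eta)}-\partial_t\log\nu_t(\eta)\Big)\leq\mu_t[F_t].
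\]
Apply \eqref{eq:replace} to the sum in Lemma \ref{lem:defect}. The term of a block $B$ is the product
\[
\Big(\sum_av_i^a(t,x_B)\eta_B(a)\Big)\Big(\sum_b\partial_i\psi^b(t,x_B)\eta_B(b)\Big).
\]
Both factors vanish when $\eta_B=\rho(t,x_B)$, because $\sum_aV^a=0$ and $\sum_b\nabla\rho^b=0$. Therefore
\[
\frac{F_t}n\leq C\Big(S_t+R_\ell+\frac1\ell\Big)+o(1),\qquad
S_t(\eta):=\frac\ell n\sum_B\sum_c\big(\eta_B(c)-\rho^c(t,x_B)\big)^2 .
\]
Let $Z_{B,c}=\ell(\eta_B(c)-\nu_t[\eta_B(c)])^2$. Hoeffding's inequality gives $\nu_t(Z_{B,c}>s)\leq2e^{-2s}$, and so $\nu_t[e^{Z_{B,c}}]\leq3$. For a fixed colour and a fixed direction these variables are independent under $\nu_t$. By \eqref{eq:ent}, their sum has $\mu_t$-mean at most $H_t+\frac n\ell\log3$. Since $\nu_t[\eta_B(c)]=\rho^c(t,x_B)+O(\ell/N)$, it follows that
\begin{equation}\label{eq:S}
\mu_t[S_t]\leq C\Big(\frac{H_t}n+\frac1\ell\Big)+o(1).
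\end{equation}
Together with \eqref{eq:Rsmall}, these bounds give $\frac{H_t}n\leq C\int_0^t\frac{H_r}n\dd r+C\ell^{-1/2}+o(1)$. We apply Gronwall's lemma and let first $N\to\infty$, then $\ell\to\infty$. This shows that $\sup_tH_t=o(n)$.

\smallskip\noindent{\bf Step 3: Conclusion.}
By Hoeffding's inequality, a deviation of fixed size in \eqref{eq:lln} has $\nu_t$-probability exponentially small in $n$. So \eqref{eq:lln} follows from \eqref{eq:ent} and $H_t=o(n)$.

Finally, apply \eqref{eq:replace} in \eqref{eq:cost}, and then replace $\eta_B$ by $\rho(t,x_B)$. The latter causes an error of at most $C\sqrt{S_t}$. By \eqref{eq:Rsmall} and \eqref{eq:S}, all errors vanish as $N\to\infty$ and then $\ell\to\infty$. Since $\sum_aV^a=0$, we have $\sum_{a,b}\rho^a\rho^b(v_i^a-v_i^b)^2=2\sum_a\rho^a(v_i^a)^2$. What remains is thus a Riemann sum for $\cA(\rho,V)$.
\end{proof}

We turn to upper bounds. For events $\Omega_N$ write $\rate(\Omega_N):=-\limsup_Na_N^{-1}\log\bP(\Omega_N)$.

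\begin{proposition}\label{prop:upper}
For $\delta,L>0$, $m\geq1$ and Lipschitz $u$, the following assertions hold.
\begin{enumerate}[(i)]
\item $\rate(\omega_m(\Pi_N)>2\delta)\geq m\delta^4/4$.
\item $\rate(\cA(\sL_m\Pi_N)>L)\geq L$.
\item $\rate(|J_m(\Pi_N,u)|>\delta)\to\infty$ as $m\to\infty$.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) On this event there are a set $Z$ of at least $\delta n$ particles and, for $z\in Z$, an index $j(z)$ and a vector $f(z)\in\{\pm\mathbf e_1,\dots,\pm\mathbf e_d\}$ such that the stopping time
\[
\vartheta_z:=\inf\big\{t\geq t_{j(z)}:f(z)\cdot(X^z_t-X^z_{t_{j(z)}})>\delta\big\}
\]
is at most $t_{j(z)+1}$. Fix one of the at most $(2dm+1)^n$ choices of $(Z,j,f)$, and let $A=m\delta^2/2$. Put $w^z_t=Af(z)$ if $z\in Z$ and $t_{j(z)}<t\leq\min\{\vartheta_z,t_{j(z)+1}\}$, and $w^z_t=0$ otherwise. Since $\sum_e(\nabla_ew)^2\leq4\sum_z|w^z|^2$, on the corresponding event we have $Y(w)\geq A\delta^2-A^2/m=m\delta^4/4$. Now use Lemma \ref{lem:mart} and a union bound.

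(ii) Let $\Sigma$ be a finite $\eps$-dense subset of $[-m,m]^d$ and let $\cC=\Sigma^m$. For a deterministic colouring $z\mapsto(c_0^z,\dots,c^z_{m-1})\in\cC$, put $w^z_t=c_j^z$ on $(t_j,t_{j+1}]$. For any real numbers $q_a$ we have $\sum_{a,b}(q_a-q_b)^2\eta_B(a)\eta_B(b)\leq2\sum_aq_a^2\eta_B(a)$. Hence \eqref{eq:replace} gives
\[
\frac1{4n}\sum_e(\nabla_ew_t)^2\leq\frac1{2n}\sum_z|w^z_t|^2+C\Big(R_\ell(\eta_{t-})+\frac1\ell+\frac\ell N\Big).
\]
With $\xi_j^z:=m(X^z_{t_{j+1}}-X^z_{t_j})$ we have $\cA(\sL_m\Pi_N)=\frac1{2mn}\sum_{z,j}|\xi^z_j|^2$, and therefore
\[
Y(w)\geq\cA(\sL_m\Pi_N)-\frac1{2mn}\sum_{z,j}|\xi_j^z-c_j^z|^2
-C\Big(\int_0^1R_\ell(\eta_t)\dd t+\frac1\ell+\frac\ell N\Big).
\]
For every realisation, one of the $|\cC|^n$ colourings satisfies $|\xi_j^z-c_j^z|\leq\eps$ for all $z,j$. By a union bound and Lemmas \ref{lem:mart} and \ref{lem:block}, the rate in (ii) is at least $L-\eps^2/2-C\ell^{-1/2}$. Let $\ell\to\infty$ and then $\eps\to0$.

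(iii) Let $A>0$ and put $w^z_t=\pm Au(t_j,X^z_{t_j})$ on $(t_j,t_{j+1}]$. If $z$ and $z'$ occupy the edge $e$, then
\[
(\nabla_ew_t)^2\leq CA^2\big(\osc_m(X^z)+\osc_m(X^{z'})+1/N\big),
\]
where $C$ depends only on $u$ and $d$. Thus $Y(w)\geq\pm AJ_m(\Pi_N,u)-CA^2(\omega_m(\Pi_N)+1/N)$. We distinguish whether or not $\omega_m(\Pi_N)\leq A^{-2}$. By Lemma \ref{lem:mart} and (i), the rate in (iii) is at least $\min\{A\delta-C,\ m/(64A^8)\}$. Let $m\to\infty$ and then $A\to\infty$.
\end{proof}

The last estimate is needed only for Theorem \ref{thm:words}. We use the notation of Section \ref{sec:shuffle}.

\begin{proposition}\label{prop:cheap}
Let $N\ll t\ll N^2/\log N$ and $\sigma_N\in S_N$. Then $\log p_t(\sigma_N)\geq-(200+o(1))N^3/t$. If moreover $\sum_z|\sigma_N(z)-z|=o(N^2)$, then $\log p_t(\sigma_N)=o(N^3/t)$.
\end{proposition}

\begin{proof}
By the assumption on $t$ we have $\log N!=o(N^3/t)$, and $e^{-cN^2/t}$ decays faster than every power of $N$ for each $c>0$.

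\smallskip\noindent{\bf Step 1: Uniformly small displacements.}
We claim that for fixed $\delta>0$, uniformly in $\sigma$ and $\sigma'$,
\begin{equation}\label{eq:sup}
\max_z|\sigma(z)-\sigma'(z)|\leq\delta N\quad\Longrightarrow\quad
\log p_{2t}(\sigma,\sigma')\geq-(100\delta^2+o(1))\frac{N^3}t .
\end{equation}
After relabelling we may assume that $\sigma'=\id$. Put $r=\delta N$ and $\beta=10r/t$, which tends to $0$. Give the colour $z$ to the particle $z$, and run $\beta$-biased shuffles from $\sigma$ and from $\id$ with the same clocks. Let $h$ and $h'$ be their heights for the threshold $k$. Then $h_0'(x)=(k-x)_+\leq h_0(x)$, so $h_t\geq h_t'$.

In $\sigma$ all low particles are at sites $\leq k+r$, and all high ones at sites $\geq k+1-r$. Hence $h_0(x)=h_0'(x)$ if $|x-k|\geq r$. If $|x-k|<r$, then at most $x-k+r$ high particles are at sites $\leq x$, and so $h_0(x)\leq r$. In both cases
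\[
\lambda^{h_0(x)}-\lambda^{h_0'(x)}\leq\lambda^{(3r+k-x)/2}.
\]
The heights always agree at $0$ and $N$. Lemma \ref{lem:shuffle} and the maximum principle for \eqref{eq:gartner} yield
\[
\tE\big[\lambda^{h_t(x)}-\lambda^{h'_t(x)}\big]\leq\lambda^{(3r+k-x)/2}e^{-\beta^2t/2}\leq\lambda^{(k-x)/2}e^{-5r^2/t}.
\]
If $h_t(x)\neq h_t'(x)$, then the bracket is at least $2\beta\lambda^{(k-x)/2}$, because $h_t'(x)\geq(k-x)_+$. So this event has probability at most $e^{-5r^2/t}/(2\beta)$.

The heights for all $k$ and $x$ determine the permutation. By a union bound, for large $N$ the two shuffles agree at time $t$ with probability at least $\frac12$. Thus there is $\tau$ for which $\tilde p_t(\sigma,\tau)$ and $\tilde p_t(\id,\tau)$ are both at least $1/(2\cdot N!)$. By symmetry of $p_t$ and \eqref{eq:unbias},
\[
p_{2t}(\sigma,\id)\geq p_t(\sigma,\tau)p_t(\id,\tau)\geq(2\cdot N!)^{-4}e^{-N\beta^2t},
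\]
which is \eqref{eq:sup}. Taking $\delta=1$ and replacing $t$ by $t/2$, we obtain the first assertion.

\smallskip\noindent{\bf Step 2: Collecting a few particles.}
Let $\delta\in(0,\frac14)$, let $Z$ be a set of $k\leq\delta N$ particles, and let $\sigma\in S_N$. We claim that for large $N$ there is $\tau\in S_N$ with
\begin{equation}\label{eq:collect}
\tau(z)\leq\lceil2\delta N\rceil\ \text{ for }z\in Z,\qquad
|\tau(z)-\sigma(z)|\leq2\delta N\ \text{ for }z\notin Z,
\end{equation}
and $\log p_t(\sigma,\tau)\geq-(100\delta+o(1))N^3/t$.

Give colour $0$ (low) to $Z$ and colour $1$ (high) to the other particles. Run the shuffle from $\sigma$ with $\beta=10N/t$. At most $2\delta N$ edges carry two colours. In view of \eqref{eq:unbias}, it suffices to show that the state at time $t$ satisfies \eqref{eq:collect} with probability at least $\frac12$.

The supersolution $1+\lambda^{k-x}+\lambda^{(3N-x)/2}e^{-\beta^2s/2}$ dominates $\tE\lambda^{h_s(x)}$ for $s=0$ and for $x\in\{0,N\}$, hence everywhere. For $x=\lceil2\delta N\rceil$ we get
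\[
\tP(h_t(x)\geq1)\leq\frac1{2\beta}\big(e^{-20\delta N^2/t}+e^{-5N^2/t}\big)\to0 .
\]
This takes care of the first condition.

For the second, consider the rank of a fixed high particle among all high particles, counted from the left, and let $j_0$ be its initial value. The rank is changed only by the third family of clocks, while the colour pattern is determined by the first two. Conditionally on the first two families, the rank is therefore a random walk which crosses $(j,j+1)$ in either direction at a time-dependent rate $c_s(j)\in\{0,\frac12\}$. Let $|\theta|\leq1$, and let $f_s(j)$ be $e^{\theta(j-j_0)}$ times the conditional probability of rank $j$ at time $s$. Then
\[
\frac{\mathrm d}{\mathrm ds}\sum_jf_s(j)^2
=2\sum_jc_s(j)\big(2\cosh(\theta)f_s(j)f_s(j+1)-f_s(j)^2-f_s(j+1)^2\big)
\leq2\theta^2\sum_jf_s(j)^2 ,
\]
so that $f_t(j)\leq e^{\theta^2t}$. With $\theta=\pm\delta N/(2t)$ we see that each rank $j$ with $|j-j_0|\geq\delta N$ has probability at most $e^{-\delta^2N^2/(4t)}$. Thus, with probability tending to one, no rank has changed by more than $\delta N$. The position of a high particle exceeds its rank by a number between $0$ and $k$, and the claim follows.

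\smallskip\noindent{\bf Step 3: Joining the pieces.}
Suppose that $\sum_z|\sigma_N(z)-z|=o(N^2)$. For large $N$ the set $Z=\{z:|\sigma_N(z)-z|>\delta N\}$ has at most $\delta N$ elements. Apply Step 2 with this set to $\sigma_N$ and to $\id$, and call the resulting permutations $\tau$ and $\tau'$. By \eqref{eq:collect} we have $\max_z|\tau(z)-\tau'(z)|\leq5\delta N$. Using \eqref{eq:sup}, we obtain
\[
\log p_{4t}(\sigma_N,\id)\geq\log\big(p_t(\sigma_N,\tau)p_{2t}(\tau,\tau')p_t(\tau',\id)\big)
\geq-(200\delta+2500\delta^2+o(1))\frac{N^3}t .
\]
Replace $t$ by $t/4$ and let $\delta\to0$.
\end{proof}

\subsection{Conclusion of the argument}\label{sec:end}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The sublevel sets of $I$ are compact by Lemma \ref{lem:flows}.

\smallskip\noindent{\bf Lower bound.}
Let $\Pi$ be admissible and $\eps>0$. It suffices to prove that
\begin{equation}\label{eq:lower}
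\liminf_{N\to\infty}\frac1{a_N}\log\bP\big(W(\Pi_N,\Pi)\leq5\sqrt d\,\eps\big)\geq-\cA(\Pi).
\end{equation}
By the continuity of the paths and Proposition \ref{prop:upper}(i), we can fix $m$ such that
\begin{equation}\label{eq:m}
\omega_m(\Pi)\leq\eps,\qquad\rate(\omega_m(\Pi_N)>\eps)>\cA(\Pi).
\end{equation}
Choose a finite set $\cC\subset Q^{m+1}$ and a Borel map $\col=(\col_0,\dots,\col_m):D\to\cC$ such that $\sum_j|\gamma_{t_j}-\col_j(\gamma)|\leq\eps/2$ for all $\gamma$. Proposition \ref{prop:reg} provides a regular flow with $\cA(\rho,V)\leq\cA(\Pi)$ and
\[
\sum_c\Big|\int_Q\rho^c(0,x)\dd x-\Pi(\col=c)\Big|<\eps,\qquad
\sum_{j,c}\int_Q|x-c_j|\,\rho^c(t_j,x)\dd x<\eps .
\]
Consider the laws of Definition \ref{def:tilt}, and let $c^z=\eta_0(z)$ be the colour of the particle $z$. Let $\Omega_N$ be the event that
\[
\sum_c\Big|\frac1n\#\{z:c^z=c\}-\Pi(\col=c)\Big|<\eps,\qquad
\frac1n\sum_{j,z}|X^z_{t_j}-c_j^z|<\eps .
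\]
By Proposition \ref{prop:follow} we have $\tP(\Omega_N)\to1$, and \eqref{eq:ent} gives $\liminf_Na_N^{-1}\log\bP(\Omega_N)\geq-\cA(\Pi)$. By \eqref{eq:m}, the same bound holds for $\Omega_N\cap\{\omega_m(\Pi_N)\leq\eps\}$.

On the latter event, couple a uniformly chosen particle $z$ and a path $\gamma$ with law $\Pi$ so that $c^z=\col(\gamma)$ with probability at least $1-\eps$. When the colours agree,
\[
\sup_t|X_t^z-\gamma_t|\leq\sqrt d\,\big(\osc_m(X^z)+\osc_m(\gamma)\big)+\sum_j|X^z_{t_j}-c^z_j|+\frac\eps2 .
\]
Otherwise the distance is at most $\sqrt d$. Taking the mean, we get $W(\Pi_N,\Pi)\leq5\sqrt d\,\eps$, and \eqref{eq:lower} follows.

\smallskip\noindent{\bf Upper bound.}
Let $F$ be closed. We may assume that $\inf_FI>0$, and fix $0<L<\inf_FI$. Let $(u_l)$ be a sequence of Lipschitz fields which is dense in $C([0,1]\times Q;\R^d)$. By Proposition \ref{prop:upper}, for every $k$ there is $m_k\geq k$ such that the set
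\[
G_k:=\Big\{\Pi:\ \omega_{m_k}(\Pi)\leq\tfrac1k,\quad\cA(\sL_{m_k}\Pi)\leq L,\quad
\max_{l\leq k}|J_{m_k}(\Pi,u_l)|\leq\tfrac1k\Big\}
\]
satisfies $\rate(\Pi_N\notin G_k)\geq L$. It is thus enough to find $k$ such that, for all large $N$, no realisation of $\Pi_N$ lies in $F\cap G_k$.

If there is no such $k$, we can choose realisations $\Pi^k\in F\cap G_k$ of $\Pi_{N_k}$ with $N_k\to\infty$. By Lemma \ref{lem:flows}(ii), a subsequence of $\sL_{m_k}\Pi^k$ converges to some $\Pi$ with $\cA(\Pi)\leq L$. Along this subsequence also $\Pi^k\to\Pi$, so $\Pi\in F$. As $\Pi$ is concentrated on continuous paths, its time marginals are the limits of those of $\Pi^k$, and hence uniform. Finally, Lemma \ref{lem:flows} gives
\[
J(\Pi,u_l)=\lim_kJ(\sL_{m_k}\Pi^k,u_l)=\lim_kJ_{m_k}(\Pi^k,u_l)=0
\]
for every $l$. Thus $\Pi$ is admissible and $I(\Pi)\leq L$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:words}]
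We first work in continuous time.

\smallskip\noindent{\bf The heat kernel.}
We claim that whenever $N\ll T\ll N^2/\log N$,
\begin{equation}\label{eq:varadhan}
\lim_{N\to\infty}\frac T{N^3}\log p_T(\sigma_N)=-\cE(\mu).
\end{equation}
The map $\gamma\mapsto(\gamma_0,\gamma_1)$ is continuous on $D$. By Theorem \ref{thm:main} and the contraction principle, $\mu_{X_1}$ satisfies a large deviation principle with speed $N^3/T$ and lower semicontinuous rate function $\cE$. The upper bound for closed balls shrinking to $\mu$ shows that the upper limit in \eqref{eq:varadhan} is at most $-\cE(\mu)$. In view of Proposition \ref{prop:cheap}, this also gives $\cE(\mu)<\infty$.

Let $\eps\in(0,\frac12)$. Apply the lower bound, with $(1-2\eps)T$ in place of $T$, to balls shrinking to $\mu$ sufficiently slowly. Since $\log N!=o(N^3/T)$, we find permutations $\tau_N\to\mu$ with
\[
\log p_{(1-2\eps)T}(\tau_N)\geq-\Big(\frac{\cE(\mu)}{1-2\eps}+o(1)\Big)\frac{N^3}T .
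\]
The $1$-Wasserstein distance between $\mu_{\sigma_N}$ and $\mu_{\tau_N}$ tends to zero, and by Birkhoff's theorem it is attained by a matching of the atoms. Hence there are $\alpha_N\in S_N$ with
\[
\sum_{z=1}^N\big(|\alpha_N(z)-z|+|\tau_N\alpha_N(z)-\sigma_N(z)|\big)=o(N^2).
\]
Both $\alpha_N$ and $\alpha_N':=\sigma_N(\tau_N\alpha_N)^{-1}$ thus satisfy the second hypothesis of Proposition \ref{prop:cheap}. Since
\[
p_T(\sigma_N)\geq p_{\eps T}(\alpha_N')\,p_{(1-2\eps)T}(\tau_N)\,p_{\eps T}(\alpha_N),
\]
we obtain \eqref{eq:varadhan} by letting $\eps\to0$.

\smallskip\noindent{\bf The number of words.}
Put $T=2M/(N-1)$, so that $a_N\sim N^4/(2M)$ and $\log N!\ll a_N\ll M$. Let $q_m(\sigma)$ be the number of words of length $m$ for $\sigma$, divided by $(N-1)^m$. Then $p_t=\sum_m\bP(Z_t=m)q_m$, where $Z_t$ is a Poisson variable with mean $t(N-1)/2$. By symmetry $q_{2j}(\id)=\sum_\tau q_j(\tau)^2\geq1/N!$, and therefore $q_{m+2j}\geq q_m/N!$. Moreover $q_m(\sigma_N)=0$ unless $m-M$ is even. It follows that
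\begin{align*}
p_{(1-\eps)T}(\sigma_N)&\leq N!\,q_M(\sigma_N)+\bP(Z_{(1-\eps)T}>M),\\
p_{(1+\eps)T}(\sigma_N)&\geq\frac{q_M(\sigma_N)}{N!}\,\bP\big(Z_{(1+\eps)T}\in\{M,M+2,\dots\}\big).
\end{align*}
The first Poisson probability is exponentially small in $M$, and the second tends to $\frac12$. Using \eqref{eq:varadhan} and letting $\eps\to0$, we get $\log q_M(\sigma_N)=-(\cE(\mu)+o(1))a_N$. This is (i).

\smallskip\noindent{\bf The typical word.}
With the same $T$, let $\Omega_N$ be the event that exactly $M$ exchanges occur and $X_1=\sigma_N$. Since $\bP(Z_T=M)$ is of order $M^{-1/2}$, part (i) gives $\log\bP(\Omega_N)=-(\cE(\mu)+o(1))a_N$.

The set of minimisers in \eqref{eq:least} is non-empty and compact. Let $O$ be an open neighbourhood of it. Let $F_r$ be the closed set of all $\Pi\notin O$ under which the law of $(\gamma_0,\gamma_1)$ is within distance $r$ of $\mu$. Since $I$ has compact sublevel sets, $\inf_{F_r}I>\cE(\mu)$ for some $r>0$. For large $N$,
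\[
\bP(\Pi_N\notin O\mid\Omega_N)\leq\bP(\Pi_N\in F_r)/\bP(\Omega_N),
\]
and this tends to zero by Theorem \ref{thm:main}.

Conditionally on $\Omega_N$, the exchanges form a uniformly chosen word for $\sigma_N$, and their times are the order statistics of $M$ independent uniform variables. The maximal distance of these times from the times $j/(M+1)$ tends to zero in probability. It bounds the Skorokhod distance between the corresponding trajectories, and (ii) follows.
\end{proof}

\begin{remark}
The condition $M\ll N^3/\log N$ cannot be relaxed. There are $N^{(1-o(1))N}$ permutations of either parity which preserve consecutive intervals of length $\lfloor N/\log N\rfloor$. They converge to the identity permuton, for which $\cE=0$, and one of them has $q_M\leq N^{-(1-o(1))N}$. So Theorem \ref{thm:words}(i) fails if $N^4/M=O(N\log N)$.
\end{remark}

\end{document}
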